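\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathscr O}
\newcommand{\cA}{\mathscr A}
\newcommand{\cB}{\mathscr B}
\newcommand{\cE}{\mathscr E}
\newcommand{\cG}{\mathscr G}
\newcommand{\cL}{\mathscr L}
\newcommand{\cV}{\mathscr V}
\newcommand{\bK}{\mathbb K}
\newcommand{\bZ}{\mathbb Z}
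\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\pi_1^{\textnormal{\'et}}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{Fundamental groups of singular $F$-split varieties via canonical lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the \'etale fundamental group of the regular locus of a normal projective globally $F$-split variety is virtually nilpotent of class at most two. There is no hypothesis on the singularities, the canonical class, the dimension or the characteristic, and class two does occur. We construct a rational quotient of a finite cover which carries the fundamental group, and we lift this quotient to a special quasi-projective variety in characteristic zero. The result then follows from a recent theorem of Jiang and Li.
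\end{abstract}

\maketitle

\section{Introduction}

Campana \cite{Cam04,Cam11} predicted that varieties with no part of general type have small fundamental groups. His conjecture for compact K\"ahler manifolds was recently proved in \cite{OAI}, and Jiang and Li \cite{JL} proved that special quasi-K\"ahler manifolds have virtually two-step nilpotent fundamental groups. For the corresponding problem on log Calabi--Yau pairs, see \cite{GLM}. In characteristic $p>0$, the counterparts of log Calabi--Yau varieties are the globally $F$-split varieties \cite{SS}. One therefore expects $\fg(X_\reg)$ to be virtually nilpotent for every normal projective globally $F$-split $X$.

The earlier results known to us require more of $X$. If $X$ is globally $F$-regular, the group is finite by \cite{CRST}, with a second proof in \cite{JLR}. Smooth $F$-split varieties with trivial, or numerically flat, tangent bundle are quotients of abelian varieties \cite{MS,EY}. Partial results for $K$-trivial varieties appear in \cite{PZ}. We treat the general case.

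\begin{theoremA}[Theorem \ref{thm.main}]
Let $X$ be a normal projective globally $F$-split variety over an algebraically closed field of characteristic $p>0$. Then $\fg(X_\reg)$ has an open subgroup which is nilpotent of class at most two.
\end{theoremA}

This is a statement about the full \'etale fundamental group, including covers that are wildly ramified over the singular locus. It is sharp: there is an $F$-split intersection of two cubics in $\mathbb P^5$ for which the group is not virtually abelian (Example \ref{ex.join}).

We do not lift $X$ to characteristic zero. We lift only a quotient that sees its covers.

\begin{theoremB}[Theorem \ref{thm.lift}]
For $X$ as above, an open subgroup of $\fg(X_\reg)$ is a quotient of $\fg(V^\circ)$, where $V^\circ$ is a smooth complex quasi-projective variety that is special in the sense of Campana.
\end{theoremB}

Theorem A follows from Theorem B and \cite{JL}, and this is our only use of that preprint. The coordinates needed for the lift come from the next result, which turns separable covers into inseparable ones. Large towers are defined in Section \ref{ss.large}; they are the towers carried by the base of a Shafarevich map.

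\begin{theoremC}[Theorem \ref{thm.roots}]
Suppose that a subfield $L\subseteq k(X)$ has a large tower of Galois extensions which induce \'etale covers of $X_\reg$. Then for every $q=p^e$ there is a finite \'etale cover $U'\to X_\reg$ such that $L^{1/q}$ is contained in the span of the $q$-th roots of those functions on $U'$ whose divisors are divisible by $q$.
\end{theoremC}

These functions serve as Serre--Tate coordinates. The lift they define is modelled on the canonical lifts of Mehta, Nori and Srinivas \cite{MS}. Our quotient is not proper, so algebraization needs a separate argument. For this we show that divisor classes become divisible by $p$ in the \'etale tower (Proposition \ref{prop.divisible}).

\section{Preliminaries}

\begin{convention}
The field $k$ is algebraically closed of characteristic $p$, and $q$ denotes a power of $p$. We fix a normal projective globally $F$-split variety $X$ of dimension $d$, with function field $K$ and very ample sheaf $\cO(1)$. We assume $d\ge2$, since $F$-split curves have genus at most one. An open subset is \emph{big} if its complement has codimension at least two. For a reflexive sheaf, $F^{i*}$ denotes the reflexive pullback by the $i$-th power of the absolute Frobenius. A sheaf is \emph{generically generated} if its global sections generate it at the generic points of its support.
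\end{convention}

\subsection{Splittings and covers}

The group $\Gamma=\fg(X_\reg)$ is a quotient of the fundamental group of a general complete intersection curve, so it is topologically finitely generated. Write $\Gamma=\Gal(K_\infty/K)$, where $K_\infty$ is the union of finite Galois extensions $K=K_0\subseteq K_1\subseteq\cdots$. Let $X_j$ be the normalization of $X$ in $K_j$. A splitting of Frobenius pulls back along \'etale maps and extends over codimension two. So each $X_j$ is $F$-split, and we may replace $X$ by any $X_j$.

A \emph{place} is an extension to $K_\infty$ of the valuation of a prime divisor of $X$. It has value group $\bZ$ and extends uniquely to $K_\infty^{\perf}$. Fix a splitting $\psi$, viewed as a $p^{-1}$-linear map, and put $\varphi(y^{1/p^e})=\psi^e(y)$. This defines a $K_\infty$-linear map $\varphi:K_\infty^{\perf}\to K_\infty$ with
\begin{equation}\label{eq.phi}
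\varphi(1)=1,\qquad v(\varphi(y))\ge\lfloor v(y)\rfloor\quad\text{for every place }v.
\end{equation}
Set
\[
T=\{x\in (K_\infty^{\perf})^\times \mid v(x)\in\bZ\text{ for every place }v\},\qquad \bK=K_\infty[T].
\]
For $x\in T$, the element $\varphi(x)/x$ has no poles and so is constant. Hence $\varphi(x)=0$ unless $x\in K_\infty$. It follows that
\[
\bK=\bigoplus_{x\in T/K_\infty^\times}K_\infty x
\]
is a field graded by $T/K_\infty^\times$, and that the component of $y$ in $K_\infty x$ is $x\varphi(y/x)$.

\begin{lemma}\label{lem.gen}
There is an integer $c>0$ such that, for every finite surjection $\pi:Y\to X$ from a normal variety, $(\pi_*\cO_Y)^\vee(c)$ is globally generated on a big open set.
\end{lemma}

\begin{proof}
For $e\gg0$, the sheaf $(\pi_*F^e_*\omega_Y)(d+1)$ is $0$-regular by Serre vanishing. The Frobenius trace maps it onto $(\pi_*\omega_Y)(d+1)$ in codimension one. Now multiply by the sections of a globally generated twist of $\omega_X^\vee$.
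\end{proof}

\subsection{Results used from the literature}

Write Hilbert polynomials as $\chi(\cE(m))=\sum_l a_l(\cE)\binom{m+d-l}{d-l}$.

\begin{theorem}\label{thm.quoted}
\begin{enumerate}
\item \cite[Section 3.2]{JLR} On a normal projective globally $F$-split variety, every slope semistable torsion-free sheaf is strongly semistable.
\item \cite[Theorem 4.4]{Lan04} On a polarized normal projective variety, the reflexive sheaves with $a_0$ and $a_1$ fixed, $a_2$ bounded below and $\mu_{\max}$ bounded above form a bounded family.
\item \cite{CRST,Pol} If $R$ is a complete strongly $F$-regular local ring with residue field $k$, then $\fg((\Spec R)_\reg)$ and the torsion subgroup of $\Cl(R)$ are finite.
\item \cite{JL} The fundamental group of a special smooth complex quasi-projective variety is virtually nilpotent of class at most two.
\end{enumerate}
\end{theorem}

Recall that a smooth quasi-projective variety with simple normal crossing compactification $(V,\Delta)$ is \emph{special} if, for each $a\geq1$, no rank one subsheaf of $\Omega_V^a(\log\Delta)$ has Iitaka dimension $a$ \cite{Cam11}.

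\subsection{Large towers}\label{ss.large}

Fix an algebraically closed field $\Omega\supseteq K_\infty$ of infinite transcendence degree over $k$. In this subsection, $A$ and $A'$ denote algebraically closed subfields of $\Omega$ containing $k$ and of finite transcendence degree over it.

\begin{definition}
Let $L$ be finitely generated over $k$. A tower of finite Galois extensions $L_j/L$ with union $L_\infty$ is \emph{large} if $A\cdot L_\infty$ is finitely generated over $A$ only when $L\subseteq A$.
\end{definition}

Consider a subvariety $V$, defined over $A$, of a model on which the tower is \'etale. We say that $V$ has \emph{finite monodromy} if the components of its preimages have bounded degree over $V$. If $z$ is a generic point of $V$ over $A$ with compatible lifts $z_j$, this says that $A(z_1,z_2,\dots)$ is finitely generated over $A$.

The next lemma is the Shafarevich map of Campana and Koll\'ar \cite{Cam94,Kol93}. We include a proof that is valid in characteristic $p$.

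\begin{lemma}\label{lem.shaf}
After replacing $X$ by some $X_j$, there are a subfield $k\subseteq L\subseteq K$ and a large tower $L_j/L$ with $K_j=KL_j$ for all $j$.
\end{lemma}

\begin{proof}
Let $x_j\in X_j(\Omega)$ be the points given by $K_j\subseteq\Omega$, and put $x=x_0$. Let $r$ be the largest dimension of a subvariety of $(X_\reg)_\Omega$ through $x$ with finite monodromy. A generic point of such a subvariety is generic in $X$ over $k$. After applying an automorphism of $\Omega$, we therefore find one, $V$, of dimension $r$, which is the locus of $x$ over some $A$.

We claim that $V$ is unique. Let $V'$ over $A'$ be another, and let $V'_j$ be the locus of $x_j$ over $A'$. Choose $i$ so that $V'_j\to V'_i$ is birational for $j\ge i$. Let $k'\subseteq A'$ be a field of definition of $V_i'$, finitely generated over $k$. Take compatible generic points $z_j\in V'_j$ over the algebraic closure of $AA'K$, and put $E=A\,k'K_\infty(z_i)$. This field is finitely generated over $A$.

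An automorphism of $\Omega$ over $E$ preserves $V'_j$, because $V'_j$ is the only component over $V'_i$ that contains $x_j$. So it fixes $z_j$. As $z_j$ is separable over $E$, it is $E$-rational. Hence the locus of $z_0$ over $A$ has finite monodromy. This locus contains $V'$, hence $x$, hence $V$. Maximality of $r$ gives $V=V'$.

Thus $V$ is invariant under $\operatorname{Aut}(\Omega/K)$, so its minimal field of definition lies in $A\cap K^{\perf}$. The algebraic closure of that field has the form $\overline L$ with $L=K\cap\overline L$. Then $K$ has transcendence degree $r$ over $L$, and $\overline LK_\infty$ is finite over $\overline LK$. After replacing $K$ by some $K_j$ and $L$ by $K_j\cap\overline L$, we have $K_\infty\subseteq\overline LK$. Galois theory gives $K_j=KL_j$ with $L_j=K_j\cap\overline L$.

Suppose finally that $AL_\infty$ is finitely generated over $A$. Move $A$ by an automorphism over $\overline L$ so that $A\overline L$ is independent from $K$ over $\overline L$. The locus of $x$ over $A$ then has finite monodromy and dimension $r+\operatorname{trdeg}(AL/A)$. So $L\subseteq A$.
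\end{proof}

The argument for the following lemma is that of Di Cerbo and Di Cerbo \cite{DD}.

\begin{lemma}\label{lem.span}
Let $L_j/L$ be large. Let $Y$ be a normal projective model of $L$ with a very ample divisor $H$, and let $Y_j$ be its normalization in $L_j$. For every $\varepsilon>0$ there is $j$ such that $H^0(Y_j,\lfloor\varepsilon q\rfloor H)$ spans $L_j$ over $L_j^q$ for all $q\gg0$.
\end{lemma}

\begin{proof}
Work over $\Omega$ at the generic points $y_j\in Y_j(\Omega)$, and fix an integer $N$. We show the following by induction on $\dim Z$. For each subvariety $Z\ni y_i$ and all $j\gg0$, every curve $C\ni y_j$ that maps into $Z$ satisfies
\[
H\cdot C\ge N\operatorname{mult}_{y_j}C .
\]
The inequality passes from a curve to its covers, since the tower is \'etale at $y_j$.

If $\dim Z>0$, then $Z$ has infinite monodromy by largeness. So the components $Z'$ over $Z$ through $y_j$ have degree tending to infinity, while their multiplicity at $y_j$ is bounded. For $j$ and then $m$ large, a dimension count gives a nonzero section of $mH|_{Z'}$ vanishing to order $Nm$ at $y_j$. Curves in $Z'$ outside its zero set satisfy the inequality. The inductive hypothesis applies to the finitely many components of these zero sets.

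So the Seshadri constant of $H$ at $y_j$ tends to infinity. Put $n=\dim Y$. Once this constant exceeds $n/\varepsilon$, the sections of $\lfloor\varepsilon q\rfloor H$ separate $nq$-jets at $y_j$ for $q\gg0$. They then span $L_j\otimes_{L_j^q}L_j$ over $L_j$, because the ideal of the diagonal in this ring has vanishing $nq$-th power.
\end{proof}

\section{Positive subalgebras of Frobenius}

Call a torsion-free sheaf $\cE$ on $X$ \emph{Frobenius generated} if there is $m$ such that $(F^{i*}\cE^{\vee\vee})(m)$ is generically generated for all $i\geq0$. The goal of this section is the following.

\begin{proposition}\label{prop.flat}
If a reflexive subalgebra $\cB\subseteq\cO_X^{1/p^a}$ is Frobenius generated, then its generic stalk is contained in $\bK$.
\end{proposition}

On smooth varieties, the passage from positivity of this kind to numerical flatness appears in \cite{FL,EY}. To handle singularities we need an estimate from the theory of local Chern classes of Wahl and Langer \cite{Wah,Lan25}.

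\begin{lemma}\label{lem.chi}
Let $S$ be a normal projective surface. For reflexive sheaves $\cG$ of rank $r$ with torsion determinant, $|\chi(F^*\cG)-p^2\chi(\cG)|$ is bounded in terms of $S$ and $r$.
\end{lemma}

\begin{proof}
Let $\sigma:\widetilde S\to S$ be a log resolution with exceptional locus $E$, and put $\widetilde\cG=(\sigma^*\cG)^{\vee\vee}$. Since $\cG$ is Cohen--Macaulay, it locally needs only a bounded number of generators. These generate $\widetilde\cG$ and $F^*\widetilde\cG$ off a finite set. So both bundles are nef on the exceptional curves and have $R^1\sigma_*$ of bounded length.

For any vector bundle $\mathscr W$ there is an exact sequence
\[
0\to\sigma_*\mathscr W\to(\sigma_*\mathscr W)^{\vee\vee}\to H^1_E(\mathscr W)\to R^1\sigma_*\mathscr W .
\]
As $\sigma_*\widetilde\cG=\cG$, the length of $H^1_E(\widetilde\cG)$ is bounded. Its dual $R^1\sigma_*(\widetilde\cG^\vee\otimes\omega_{\widetilde S})$ surjects onto $H^1(C,\widetilde\cG^\vee\otimes\omega_{\widetilde S})$ for each exceptional curve $C$. Riemann--Roch then bounds $\deg\widetilde\cG|_C$, and hence all slopes of $F^*\widetilde\cG|_C$.

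Choose an effective exceptional divisor $Z$ with $-Z$ relatively ample. The bound on slopes bounds the length of $H^1_E(F^*\widetilde\cG)=\varinjlim H^0(F^*\widetilde\cG\otimes\cO_{mZ}(mZ))$. Moreover $c_1(\widetilde\cG)$ is numerically an exceptional divisor with bounded coefficients. Riemann--Roch on $\widetilde S$ now gives
\[
\chi(\cG)=-c_2(\widetilde\cG)+O(1),\qquad \chi(F^*\cG)=-p^2c_2(\widetilde\cG)+O(1).\qedhere
\]
\end{proof}

For the next lemma, compare \cite{Loc}.

\begin{lemma}\label{lem.Ftrivial}
Let $U$ be a big smooth open subset of a normal projective $F$-split variety. A vector bundle on $U$ which is trivialized by a power of Frobenius is a direct sum of torsion line bundles.
\end{lemma}

\begin{proof}
Frobenius is faithfully flat on $U$, and $H^0(U,\cO)=k$. So these bundles form a neutral Tannakian category, and the monodromy group of each is infinitesimal. A short exact sequence in this category splits after Frobenius pullback. It therefore splits, because $F$-splitting makes pullback injective on $\operatorname{Ext}^1$. The monodromy groups are thus connected and linearly reductive, hence diagonalizable by Nagata's theorem.
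\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.flat}]
Every torsion-free quotient of every $F^{i*}\cB$ has nonnegative degree. The pairing $\varphi(xy)$ embeds $\cB$ in $\cB^\vee$. So $\cB$ is strongly semistable of degree zero and $\cB\cong\cB^\vee$. In particular its determinant is torsion. Let $r$ be its rank.

\begin{claim}
The numbers $a_2(F^{i*}\cB)$ are bounded below.
\end{claim}

\begin{proof}[Proof of claim]
After extending $k$, restrict to a very general complete intersection surface $S$, and put $\cG_i=F^{i*}\cB|_S$. We must bound $\chi_i=\chi(\cG_i)$ below. There are exact sequences
\[
0\to\cO_S(-m)^r\to\cG_i\to N_i\to0 ,
\]
where $N_i$ is pure of dimension one and has multiplicity $\nu$ independent of $i$. If $\cG_0(b)$ is globally generated, then $N_i(bp^i)$ is generically generated.

Project the support of $N_i$ finitely to $\mathbb P^1$ by two general linear forms. The direct image of $N_i$ is a vector bundle of rank $\nu$. Multiplying the generating sections by forms of degree $\nu$ shows that its twist by $bp^i+\nu$ is generically generated on $\mathbb P^1$. Thus $\chi_i\ge-O(p^i)$.

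On the other hand, $|\chi_{i+1}-p^2\chi_i|\le C$ for some $C$ by Lemma \ref{lem.chi}. If some $\chi_i$ were less than $-C/(p^2-1)$, the sequence would decrease like $-p^{2i}$. This proves the claim.
\end{proof}

Spread out $X$, $\cB$ and the splitting over a finitely generated $\mathbb F_p$-subalgebra of $k$. After localizing, the geometric fibres $X_s$ at closed points are normal and $F$-split. We may also assume that each $\cB_s$ is a semistable reflexive sheaf of domains whose $p^a$-th powers lie in $\cO_{X_s}$.

The flat limit of $F^{i*}\cB$ along a discrete valuation ring specializing to $s$ can be taken to be a subsheaf of $F^{i*}\cB_s$ that agrees with it in codimension one. So the lower bound on $a_2$ holds at $s$. By Theorem \ref{thm.quoted}(1) and (2), the sheaves $F^{i*}\cB_s$ form a bounded family. They are all defined over one finite field, so two of them are isomorphic.

By Lange--Stuhler \cite{LS}, some $F^{i*}\cB_s$ is trivial on a Galois \'etale cover of a big open set. By Lemma \ref{lem.Ftrivial}, $\cB_s$ is a sum of torsion line bundles $\cL$ on that cover. The $p^a$-th power map $F^{a*}\cL\to\cO$ is nonzero, so it is an isomorphism. This also shows that the summands are pairwise nonisomorphic, since two embeddings of $\cL$ would have constant ratio. The Galois group therefore permutes the summands and respects these trivializations. So $F^{a*}\cB_s$ is associated with a permutation representation, and
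\[
F^{(a+1)*}\cB_s\cong F^{a*}\cB_s .
\]

The existence of such an isomorphism is a constructible condition, and it holds at all closed points. Hence it holds over $k$. By \cite{LS}, purity of the branch locus and Lemma \ref{lem.Ftrivial}, the pullback of $\cB$ to some $X_j$ is a sum of torsion rank one sheaves $\cL$. Again $F^{a*}\cL\to\cO$ is an isomorphism, which says that the nonzero rational sections of $\cL$ lie in $T$.
\end{proof}

\section{Large towers produce inseparable torsors}

\begin{theorem}\label{thm.roots}
Let $L\subseteq K$, and let $L_j/L$ be a large tower inside $K_\infty$. Then $L^{\perf}\subseteq\bK$.
\end{theorem}

Let $\cA_q$ be the integral closure of $\cO_X$ in $KL^{1/q}$, and let $c$ be as in Lemma \ref{lem.gen}. The theorem rests on the following estimate.

\begin{lemma}\label{lem.key}
For each $i$, the sheaf $(F^{i*}\cA_q)(2c)$ is generically generated for all $q\gg0$.
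\end{lemma}

\begin{proof}
Take $Y$ and $H$ as in Lemma \ref{lem.span}. Choose an effective divisor $Z$ on $X$ that bounds the poles of the functions in $H^0(Y,H)$. By integrality, the functions in $H^0(Y_j,mH)$ have poles bounded by $mZ$ at all places.

Fix $0<\varepsilon<1$, and take $j$ and $q$ as in Lemma \ref{lem.span}. Write $\cA=\cA_q$ and let $\rho$ be its rank. Let $\cV\supseteq\cA$ be the sheaf of elements of $KL^{1/q}$ with poles at most $\varepsilon Z$. At a prime divisor $P$, the ring $\cA_P$ is a discrete valuation ring of rank $\rho$ over $\cO_P$. So
\begin{equation}\label{eq.length}
\operatorname{length}_{\cO_P}\bigl(F^{i*}\cV/F^{i*}\cA\bigr)_P\le p^i\varepsilon\rho\ord_PZ .
\end{equation}

The $q$-th roots of the functions in $H^0(Y_j,\lfloor\varepsilon q\rfloor H)$ generically generate the pullback of $\cV$ along some $\pi:X_{j'}\to X$. So $\cV$ is generically a quotient of a sum of copies of $(\pi_*\cO)^\vee$. This sheaf is isomorphic to its own Frobenius pullback, as $\pi$ is \'etale in codimension one. By Lemma \ref{lem.gen}, $(F^{i*}\cV)(c)$ is generically generated. Let $\Sigma$ be the $k$-span of $\rho$ sections that form a generic basis.

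We show that most of $\Sigma$ lies in $(F^{i*}\cA)(c)$. Lemma \ref{lem.gen} gives an embedding $\cA\to\cO(c)^N$ which is split in codimension one. So elements of $\Sigma$ are $N$-tuples in a finite-dimensional space
\[
H^0\bigl(X,\cO(p^iZ)(p^ic+c)\bigr)
\]
that depends only on $i$. Such a tuple lies in $(F^{i*}\cA)(c)$ exactly when its polar parts along $Z$ vanish. A submodule of length $\ell$ in $(K/\cO_P)^N$ projects injectively to some $\ell$ of the coordinates. By \eqref{eq.length}, the sections of $(F^{i*}\cA)(c)$ in $\Sigma$ therefore have codimension at most $C_i\varepsilon\rho$, where $C_i$ is independent of $\varepsilon$ and $q$.

Put $K'=K^{1/p^i}$. These sections span a $K'$-subspace $W$ of codimension at most $C_i\varepsilon\rho$ in the algebra $R=KL^{1/q}\otimes_KK'$. It is enough to show that the products of two elements of $W$ span $R$.

Suppose that a nonzero $K'$-linear functional $\lambda$ kills all these products. Then the bilinear form $\lambda(xy)$ has rank at most $2C_i\varepsilon\rho$. Its kernel is a proper ideal of $R$, so it meets the field $KL^{1/q}$ trivially. Comparing dimensions over $K$ shows that the rank is at least $\rho/p^{id}$. This is impossible once $\varepsilon<1/(2C_ip^{id})$.
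\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.roots}]
Fix $a$. The map $y\mapsto\varphi(y^{p^a})^{1/p^a}$ is an $\cO_X$-linear retraction of $\cO_X^{\perf}$ onto $\cO_X^{1/p^a}$. The images of the $\cA_q$ increase with $q$, so they stabilize to a coherent sheaf $\cE\supseteq\cA_{p^a}$. By Lemma \ref{lem.key}, $\cE$ is Frobenius generated. So is the reflexive hull of the algebra it generates, which is spanned by products of bounded length. Proposition \ref{prop.flat} gives $L^{1/p^a}\subseteq\bK$.
\end{proof}

\section{A quotient with multiplicative coordinates}

From now on $\Gamma$ is infinite, and $X$ has been replaced as in Lemma \ref{lem.shaf}.

\subsection{Construction of the quotient}

Put
\[
\Pi=\bigcap_q\bK^q,\qquad \Lambda=\Pi\cap K_\infty,\qquad \Lambda_j=\Pi\cap K_j .
\]
The field $\Pi$ is the largest perfect subfield of $\bK$. So it is algebraically closed in $\bK$, and $\Pi=\Lambda^{\perf}$. By Theorem \ref{thm.roots} it contains $L$, and hence $L_\infty$. Thus $\Gamma$ acts faithfully on $\Lambda$, and $\Gal(\Lambda/\Lambda_0)=\Gamma$. Let $n\ge1$ be the transcendence degree of $\Lambda$ over $k$.

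Each $\bK^q$ is additively generated by homogeneous elements. So $\Pi$ is a graded subfield:
\[
\Pi=\bigoplus_{\mu\in M}\Lambda x_\mu,\qquad M\subseteq T/K_\infty^\times,\quad x_\mu\in T\cap\Pi .
\]
Taking homogeneous components of a $q$-th power shows that $\Lambda^{1/q}=\bigoplus_{q\mu=0}\Lambda x_\mu$. This has degree $q^n$ over $\Lambda$, so $M\cong(\mathbb Q_p/\bZ_p)^n$.

We call $t_1,\dots,t_n\in\Lambda$ \emph{coordinates of level $q$} if the $t_i^{1/q}$ lie in $T$ and represent a basis of $M[q]$. They form a $p$-basis of $\Lambda$, and they are also coordinates of every lower level. For multi-indices $a\in\bZ^n$ we have
\begin{equation}\label{eq.coords}
\{u\in\Lambda^\times\mid v(u)\in q\bZ\text{ for every place }v\}=\bigcup_a(\Lambda^\times)^q\,t^a .
\end{equation}

\begin{proposition}\label{prop.base}
After replacing $X$ by some $X_j$, there is a smooth quasi-projective model $B$ of $\Lambda_0$, with normalizations $B_j$ in $\Lambda_j$, such that the following hold.
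\begin{enumerate}
\item The valuations of the prime divisors of $B_j$ are exactly the nontrivial restrictions of places to $\Lambda_j$. In particular $H^0(B_j,\cO)=k$.
\item There are coordinates $t_i\in\Lambda_0$ of level $p$, and the forms $\dlog t_i$ are a basis of each $\Omega_{B_j}$.
\item The maps $B_j\to B$ are \'etale.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $v$ be a place, and let the $t_i$ be coordinates of level $q$. Work in a field $K_j$ that contains them. Write $t_i$ as a $p$-th power times a unit $u_i$ of $\cO_v$. By \eqref{eq.phi}, homogeneous components of $v$-integral elements are $v$-integral. So $\cO_v[u_1^{1/p},\dots,u_n^{1/p}]$ is normal, and hence essentially smooth over $k$. By the Jacobian criterion, the forms $\dlog t_i=\dlog u_i$ are part of a basis of $\Omega_{\cO_v}$. In particular $K/\Lambda_0$ is separable.

Suppose $v(\Lambda^\times)=e\bZ\ne0$. Take $q$ so large that each $v(t_i)/e$ is divisible by $p$, and $j$ so large that $v(\Lambda_j^\times)=e\bZ$. The ring $\cO'=\cO_v\cap\Lambda_j$ is a divisorial valuation ring, and the $\dlog t_i$ lie in the free module $\Omega_{\cO'}$ of rank $n$. They must therefore be a basis, and $\Omega_{\cO'}\otimes\cO_v\to\Omega_{\cO_v}$ is split injective. Applying this to the differential of a uniformizer gives $e=1$.

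By generic smoothness, only finitely many prime divisors of $X$ have ramification index greater than one over $\Lambda_0$. After replacing $X$ by some $X_j$ there are none, and $\Lambda_0$ contains coordinates of level $p$. The previous paragraph then applies with $q=p$ at every level.

Choose a normal projective model $\overline B$ of $\Lambda_0$ on which every prime divisor of $X$ has centre of codimension at most one. This requires extracting only finitely many valuations. Remove from $\overline B$ its singular locus and the finitely many prime divisors that are not such centres. The result satisfies (1) and (2) in codimension one. So the covers are \'etale in codimension one, and purity gives the rest.
\end{proof}

\subsection{Divisibility of divisors}

\begin{proposition}\label{prop.divisible}
For every divisor $D$ on some $B_j$ and every $q$, there is $g\in\Lambda^\times$ such that $D+\Div g$ is divisible by $q$.
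\end{proposition}

\begin{proof}
By induction we may take $q=p$, and we may assume $j=0$. Choose a closed subset $Z\supseteq X_{\mathrm{sing}}$ of codimension at least two so that $f:X\setminus Z\to B$ is a morphism.

Let $\partial_i$ be the $K_\infty^p$-linear derivations of $K_\infty^p[t]$ with $\partial_it_l=\delta_{il}t_l$. By \eqref{eq.phi} they preserve integrality at every place. Let $g_\alpha$ be local equations of $D$. Fix $i$, and let
\[
a\in H^1(X\setminus Z,\cO)
\]
be the class of the cocycle $\partial_ig_\alpha/g_\alpha-\partial_ig_\beta/g_\beta$.

The Cartier operator sends a closed form $\sum h_l\dlog t_l$ on $\Lambda$ to $\sum\psi(h_l)\dlog t_l$, and it fixes $\dlog g_\alpha$. Hence $\psi(a)=a$. We will show that the iterates $F^e(a)$ span a finite-dimensional space. This requires two local statements.

\begin{claim}\label{claim.sfr}
Suppose that $X$ is strongly $F$-regular at a closed point $y$. For $j\gg0$, the class $a$ vanishes over the completed local rings of $X_j$ above $y$.
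\end{claim}

\begin{proof}[Proof of claim]
By Theorem \ref{thm.quoted}(3), these completed local rings stabilize along the tower to a ring $(R,\fm)$. It is strongly $F$-regular, being \'etale in codimension one over such a ring. The image of the divisible torsion group $M$ in $\Cl(R)$ is finite by the same theorem, so it is zero.

Thus coordinates of level $q$ are, up to $q$-th powers in $\widehat K=\Frac R$, units congruent to $1$ modulo $\fm$. Choose compatible bases of the groups $M[q]$ and pass to the limit. We obtain $u_1,\dots,u_n\in1+\fm$ such that, for all $q$,
\[
\Lambda\subseteq\widehat K^q[u],\qquad \varphi(u^{b/q})=0\ \text{ for }b\in\bZ^n\setminus q\bZ^n .
\]
Put $\tau=\prod(u_l-1)$. Then $\varphi(\tau^{(q-1)/q})=1$. So the ideal $(u_1-1,\dots,u_n-1)$ has $F$-pure threshold at least $n$, and therefore height $n$. Since $R$ is Cohen--Macaulay, it is flat over $A=k[[u_1-1,\dots,u_n-1]]$.

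We show that $\Lambda_0\subseteq\Frac A$. Let $r/s\in\Lambda_0$ with $r,s\in R$. Choose an $R$-linear map $\theta_0:R^{1/q_0}\to R$ with $\theta_0(s^{1/q_0})=1$. For $Q=qq_0$, define
\[
\theta(z)=\varphi\bigl(\theta_0(z^{1/q_0})^{1/q}\bigr)^{Q},\qquad
\Theta(z)=\sum_{0\le b_l<Q}\theta(zu^{-b})\,u^b .
\]
The map $\Theta$ is $\widehat K^Q[u]$-linear and sends $R$ into $\bigoplus_bR^Qu^b$. Linearity gives $r\Theta(s)=s\Theta(r)$. Also $\theta(s\tau^{Q-q_0})=1$, so $\Theta(s)\tau^{Q-q_0}$ is nonzero in $k[u]/(u_l^Q-1)$.

Reducing coefficients modulo $\fm$, we obtain $r',s'\in A$ with
\[
rs'\equiv sr'\pmod{\fm^{[Q]}},\qquad s'\notin\bigl((u_1-1)^{q_0},\dots,(u_n-1)^{q_0}\bigr).
\]
Here $q_0$ is fixed and $Q$ is arbitrarily large. By Chevalley's lemma for submodules of $A^2$, the equation $rs'=sr'$ has an exact solution in $A$ with $s'\neq0$.

By flatness, each height one prime of $R$ contracts to a prime of $A$ of height at most one. Its valuation on $\Lambda_0$ is determined, up to scale, by that contraction. So $f^*D$ is the pullback of a divisor on $\Spec A$, say $\Div\gamma$. Then $g_\alpha/\gamma$ is a unit of $\widehat K^p[u]$ on the preimage of the chart of $g_\alpha$. The regular cochain $\partial_ig_\alpha/g_\alpha-\partial_i\gamma/\gamma$ has coboundary $a$.
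\end{proof}

\begin{claim}\label{claim.nonsfr}
Let $(R,\fm)$ be the local ring of a codimension two generic point of $Z$. If $R$ is not strongly $F$-regular, then the image $b\in H^2_\fm(R)$ of $a$ satisfies $\fm F^e(b)=0$ for all $e$.
\end{claim}

\begin{proof}[Proof of claim]
For $x\in\fm$ and $e\gg0$ we have $xb=\psi^e(x^{p^e}b)=0$. Suppose $b\ne0$. Let $s\in\omega_R^{(1-p)}$ correspond to $\psi$. The action of $\psi$ on $H^2_\fm(R)$ is dual to the map $\nu\mapsto\nu^ps$ on $\omega_R$. So $b$ pairs nontrivially with some element $(\nu^{p-1}s)\nu$, where $\nu^{p-1}s\in R$. As $\fm b=0$, the element $\nu^{p-1}s$ is a unit. Hence $R$ is Gorenstein and $\psi$ generates $\operatorname{Hom}_R(F_*R,R)$.

The test ideal of $R$ is $\fm$, since it is radical and $\fm$-primary. So $\psi(\fm)\subseteq\fm$. Dually, Frobenius preserves the socle of $H^2_\fm(R)$.
\end{proof}

Replace $X$ by a sufficiently high $X_j$. By the two claims, the images of all the $F^e(a)$ in $\mathscr H=\mathscr H^2_Z(\cO_X)$ are killed by the radical ideal $I_Z$ in codimension two.

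The subsheaf of $\mathscr H$ killed by $I_Z^m$ is $\mathscr Ext^2(\cO/I_Z^m,\cO)$, which is coherent. In particular $\mathscr H$ has finitely many associated points. So its sections with support of codimension at least three form $\mathscr H^2_{Z'}(\cO_X)$ for a closed set $Z'$ of codimension at least three. This sheaf is coherent by Grothendieck's finiteness theorem, because $X$ is $S_2$. It follows that one power of $I_Z$ kills the images of all the $F^e(a)$. They thus lie in a coherent subsheaf of $\mathscr H$, and the $F^e(a)$ span a finite-dimensional space.

Frobenius is injective on this space, so the space is spanned by Frobenius-fixed classes. Such classes die on Artin--Schreier covers. Hence $a$ dies on some $X_j$. In other words, there is $h_i\in K_\infty$ such that each $h_i-\partial_ig_\alpha/g_\alpha$ is regular over the chart of $g_\alpha$.

We check that $h_i\in\Lambda$. The map
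\[
y\mapsto\sum_{\mu\in M[q]}\bigl(x_\mu\varphi(y^{1/q}/x_\mu)\bigr)^q
\]
retracts $K_\infty$ onto $K_\infty^q\Lambda$ and preserves integrality at every place. So it changes $h_i$ by a function without poles, that is, by a constant. Thus $h_i\in K_\infty^q\Lambda\subseteq\bK^q$ for every $q$, as required.

Put $\eta=\sum h_i\dlog t_i$. On a suitable $B_j$, it differs from each $\dlog g_\alpha$ by a regular form. Then $d\eta$ is regular, so it has constant coefficients in the basis $\dlog t_i\wedge\dlog t_l$. It is also killed by the Cartier operator $C$, so it is zero. Likewise $C\eta-\eta$ has constant coefficients. After adding constants to the $h_i$ we get $C\eta=\eta$. By Cartier's theorem, $\eta=-\dlog g$ for some $g\in\Lambda^\times$. Comparing residues gives $D+\Div g\equiv0\pmod p$.
\end{proof}

\section{Lifting the quotient to characteristic zero}

\subsection{Lifting sections}

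We recall the Cohen subring attached to a $p$-basis, cf.\ \cite[\S1.1]{BM}. Let $\cO$ be $\Lambda$ or the valuation ring $\cO_v\subseteq\Lambda$ of a place, and let $u_1,\dots,u_n$ be a $p$-basis of $\cO$. For $q=p^N$, the ring
\[
C_N(\cO)=W_N(\cO^q)\bigl[[u_1],\dots,[u_n]\bigr]\subseteq W_N(\cO)
\]
is flat over $\bZ/p^N$, with $C_N(\cO)/p=\cO$. It is the image of the flat lift on which Frobenius is lifted by $u_i\mapsto u_i^p$.

For $\Lambda$, we use coordinates $t_i$ of level $q^2$ as the $p$-basis. For $\cO_v$, we use the units obtained by dividing the $t_i$ by powers of $z^{q^2}$, where $z$ is a uniformizer. These units are a $p$-basis by Proposition \ref{prop.base}(2). By \eqref{eq.coords}, the ring $C_N=C_N(\Lambda)$ is generated by $W_N(\Lambda^q)$ and the elements $[u]$ with $\Div u\equiv0\pmod q$. So it does not depend on the coordinates.

The ring $F^{-N}C_N\subseteq W_N(\Pi)$ contains $W_N(\Lambda)$. It is free over $C_N$ on the elements $[t^{a/q}]$ with $0\le a_i<q$, as one checks modulo $p$. Taking the coefficient of $1$ gives a $C_N$-linear retraction
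\[
r_N:W_N(\Lambda)\to C_N .
\]
By \eqref{eq.coords}, the summands are the modules $C_N[x]$ with $x\in\Lambda^{1/q}$ and $\Div x\equiv0\pmod q$. So $r_N$ is independent of choices, $\Gamma$-equivariant, and compatible with truncation. The same decomposition holds over $\cO_v$, because $[z^q]\in C_N^\times$. Hence
\begin{equation}\label{eq.rN}
r_N\bigl(W_N(\cO_v)\bigr)\subseteq C_N(\cO_v),\qquad C_N\cap W_N(\cO_v)=C_N(\cO_v).
\end{equation}

Let $D$ be a very ample divisor on $\overline B$. By Proposition \ref{prop.divisible}, choose $g_N\in\Lambda^\times$ with $D+\Div g_N\equiv0\pmod{p^N}$. The element $[g_N]$ is unique up to a unit of $C_N$. Define $S_j^m$ to be the $W(k)$-module of all $y\in W(\Lambda_j)$ such that
\begin{itemize}
\item the truncation of $y$ lies in $[g_N^m]C_N$ for every $N$;
\item $[z^{m\ord_vD}]\,y\in W(\cO_v)$ for every place $v$ that is nontrivial on $\Lambda$.
\end{itemize}
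Then $\bigoplus_mS^m_j$ is a graded domain with an action of $\Gamma$, and its ring of invariants is $\bigoplus_mS_0^m$.

\begin{lemma}\label{lem.sections}
The module $S_j^m$ is finite free over $W(k)$, and $S_j^m/p=H^0(B_j,mD)$. Its rank is $O(m^n)$.
\end{lemma}

\begin{proof}
Let $s\in H^0(B_j,mD)$. The elements $[g_N^m]\,r_N([s/g_N^m])$ do not depend on the choice of $g_N$. So they are compatible, and they are fixed by $\Gal(\Lambda/\Lambda_j)$. At a place $v$, the function $s/g_N^m$ is a regular function times a power of $z^q$. By \eqref{eq.rN}, the limit satisfies the condition on poles. Thus $s$ lifts to $S^m_j$.

If $y\in S^m_j$ reduces to zero, then its truncations lie in $p[g_N^m]C_N$. So $y/p\in W(\Pi)$ again satisfies both conditions. This proves $S^m_j/p=H^0(B_j,mD)$.

By Proposition \ref{prop.base}(1), the sections of $mD$ have poles on $X_j$ bounded by $m$ times a fixed hypersurface. They restrict injectively to a general $n$-dimensional subvariety of $X_j$ that dominates $B_j$. So $h^0(B_j,mD)=O(m^n)$. As $S_j^m$ is torsion-free and $p$-adically separated, it is finite free.
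\end{proof}

\subsection{Algebraization}

\begin{theorem}\label{thm.lift}
There is a smooth complex quasi-projective variety $V^\circ$ such that $\fg(V^\circ)$ surjects onto an open subgroup of $\fg(X_\reg)$, and the evaluation maps
\begin{equation}\label{eq.eval}
H^0(V^\circ,\Omega^{\otimes r})\otimes\cO\to\Omega^{\otimes r}
\end{equation}
are injective for all $r\geq0$. In particular $V^\circ$ is special.
\end{theorem}

\begin{proof}
If $\Gamma$ is finite, take a point. Otherwise keep the notation above, and put $\kappa=W(k)[1/p]$. Let $E_j$ be the field of ratios of elements of the same degree in $\bigoplus_mS^m_j$.

The ring $W(\Pi)$ induces a discrete valuation $w$ on $E_j$. By Lemma \ref{lem.sections}, it has uniformizer $p$ and residue field $\Lambda_j$. It follows that $E_j/E_0$ is Galois with group $\Gal(\Lambda_j/\Lambda_0)$. It also follows that $\kappa$ is algebraically closed in $E_j$, since every proper finite extension of $\kappa$ is ramified.

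Lift a transcendence basis of $\Lambda_0$ consisting of ratios of sections of $D$. The lifts are algebraically independent over $\kappa$. The bound $O(m^n)$ shows that $E_0$ is finite over the field they generate. After replacing $D$ by a multiple, we may assume that the ratios of elements of $S_0^1$ generate $E_0$. Let $\mathcal V$ be the normalization of the projective $W(k)$-scheme that these elements define. It has dimension $n+1$.

Let $Q$ be a prime divisor of $B$, and let $v$ be a place above it. The ring $\mathbf O_v=\varprojlim C_N(\cO_v)$ is $p$-adically complete and flat, with reduction $\cO_v$. So it is regular local of dimension two. Choose $y_0\in S^1_0$ whose reduction generates $\cO(D)$ at $Q$. By \eqref{eq.rN} we have $y_0^{-m}S^m_j\subseteq\mathbf O_v$.

Thus $\mathbf O_v$ dominates a local ring $A_Q$ of $\mathcal V$. The image of $A_Q$ in $\cO_v$ is $\cO_{B,Q}$, because $D$ is very ample. So $A_Q$ has dimension two, its maximal ideal generates that of $\mathbf O_v$, and the residue field extension is separable algebraic. The map of completed strict henselizations is then a surjection of two-dimensional domains, hence an isomorphism. We draw two conclusions.
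\begin{itemize}
\item The ring $A_Q$ is essentially smooth over $W(k)$, with $A_Q/p=\cO_{B,Q}$.
\item Every $E_j$ is unramified over $A_Q$, since $E_j\subseteq\Frac\mathbf O_v$.
\end{itemize}

Let $V$ be a projective resolution of $\mathcal V_\kappa$. Call a prime divisor of $V$ \emph{inner} if its local ring is a localization of some $A_Q$, and \emph{outer} otherwise.

Consider a finite-dimensional $\kappa$-space of rational sections of $\cO_V(m)$, or of $\Omega_V^{\otimes r}$, that are regular along all inner divisors. Those sections which are integral at $w$ form a $W(k)$-lattice, and they are regular on every $A_Q$. So the reduction of this lattice embeds in
\begin{equation}\label{eq.reduce}
H^0(B,mD),\quad\text{respectively}\quad H^0(B,\Omega_B^{\otimes r}).
\end{equation}

We claim that the outer divisors are numerically independent, and hence finite in number. Otherwise there are nonzero effective outer divisors $N_1\equiv N_2$ without common components. Since $\cO_V(1)$ is big, Kodaira vanishing and Riemann--Roch give $m$ such that $\cO_V(m)(lN_1-lN_2)$ has a nonzero section for every $l$. These are rational sections of $\cO_V(m)$ that are regular along the inner divisors and vanish to unbounded order along $N_2$. They span an infinite-dimensional space, contrary to \eqref{eq.reduce}.

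Let $V^\circ$ be the complement of the outer divisors. By purity, the $E_j$ define geometrically connected \'etale covers of $V^\circ$. So $\fg(V^\circ_{\overline\kappa})$ surjects onto $\Gamma$.

By Proposition \ref{prop.base}, the bundle $\Omega_B$ is trivial and $H^0(B,\cO)=k$. So sections of $\Omega_B^{\otimes r}$ that are independent over $k$ are independent over $\Lambda_0$. By \eqref{eq.reduce}, the map \eqref{eq.eval} is injective. Both this property and the geometric fundamental group are unchanged under extensions of algebraically closed fields of characteristic zero. We may therefore replace $\overline\kappa$ by $\mathbb C$.

Finally, a rank one subsheaf of $\Omega^a(\log\Delta)$ of positive Iitaka dimension would give two tensors on $V^\circ$ with nonconstant ratio. So $V^\circ$ is special.
\end{proof}

\section{Virtual nilpotency of the fundamental group}

\begin{theorem}\label{thm.main}
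If $X$ is a normal projective globally $F$-split variety over $k$, then $\fg(X_\reg)$ has an open subgroup which is nilpotent of class at most two.
\end{theorem}

\begin{proof}
Let $V^\circ$ be as in Theorem \ref{thm.lift}. By Theorem \ref{thm.quoted}(4), its topological fundamental group has a subgroup of finite index which is nilpotent of class at most two. This property passes to the profinite completion and to its quotients.
\end{proof}

\begin{corollary}
The same conclusion holds for $\fg(X)$, and for $\fg(Y)$ whenever $Y\to X$ is a proper birational morphism from a normal variety.
\end{corollary}

\begin{proof}
The variety $Y$ contains a big open subset of $X_\reg$. The fundamental group of that subset is $\fg(X_\reg)$ by purity, and it surjects onto $\fg(Y)$ by normality.
\end{proof}

The next example uses the line bundles behind the nilpotent K\"ahler groups of Campana and Carlson--Toledo \cite{Cam95,CT}.

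\begin{example}\label{ex.join}
Let $g$ be a ternary cubic form defining an ordinary elliptic curve $E$, and put
\[
X=\{g(x_0,x_1,x_2)=g(y_0,y_1,y_2)=0\}\subseteq\mathbb P^5 .
\]
This threefold is normal, and it is globally $F$-split by Fedder's criterion. Its singular locus consists of two copies of $E$. Its regular locus is the $\mathbb G_m$-bundle of $\cO_E(1)\boxtimes\cO_E(-1)$ over $E\times E$.

This bundle lifts to characteristic zero together with its compactification by a $\mathbb P^1$-bundle. So for $\ell\ne p$, the maximal pro-$\ell$ quotient of $\fg(X_\reg)$ is a central extension of $\bZ_\ell^4$ by $\bZ_\ell$. Its commutator form is the first Chern class, which is nonzero. Hence $\fg(X_\reg)$ is not virtually abelian.
\end{example}

Our argument uses a big open subset of a projective variety at several points, which suggests the following.

\begin{question}
Suppose that $X$ is $F$-split compatibly with a reduced divisor $\Delta$. Is the fundamental group that classifies covers of $X_\reg\setminus\Delta$, tamely ramified along $\Delta$, virtually nilpotent of class at most two?
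\end{question}

\begin{thebibliography}{CRST}

\bibitem[BM]{BM} P.~Berthelot and W.~Messing, \emph{Th\'eorie de Dieudonn\'e cristalline III}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[Ca94]{Cam94} F.~Campana, \emph{Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Soc. Math. France 122 (1994).

\bibitem[Ca95]{Cam95} F.~Campana, \emph{Remarques sur les groupes de K\"ahler nilpotents}, Ann. Sci. \'Ec. Norm. Sup\'er. 28 (1995).

\bibitem[Ca04]{Cam04} F.~Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier 54 (2004).

\bibitem[Ca11]{Cam11} F.~Campana, \emph{Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes}, J. Inst. Math. Jussieu 10 (2011).

\bibitem[CT]{CT} J.~Carlson and D.~Toledo, \emph{Quadratic presentations and nilpotent K\"ahler groups}, J. Geom. Anal. 5 (1995).

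\bibitem[CRST]{CRST} J.~Carvajal-Rojas, K.~Schwede and K.~Tucker, \emph{Fundamental groups of $F$-regular singularities via $F$-signature}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[DD]{DD} G.~Di Cerbo and L.~F.~Di Cerbo, \emph{On Seshadri constants of varieties with large fundamental group}, Ann. Sc. Norm. Super. Pisa 19 (2019).

\bibitem[EY]{EY} S.~Ejiri and S.~Yoshikawa, \emph{Varieties in positive characteristic with numerically flat log cotangent bundle}, preprint, 2023.

\bibitem[FL]{FL} M.~Fulger and A.~Langer, \emph{Positivity vs.\ slope semistability for bundles with vanishing discriminant}, J. Algebra 609 (2022).

\bibitem[GLM]{GLM} C.~Gachet, Z.~Liu and J.~Moraga, \emph{Fundamental groups of log Calabi--Yau surfaces}, preprint, 2023.

\bibitem[JL]{JL} T.~Jiang and J.~Li, \emph{Virtual two-step nilpotency of the fundamental groups of special quasi-K\"ahler manifolds}, arXiv:2611.14283.

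\bibitem[JLR]{JLR} E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Globally $F$-regular varieties are rationally chain connected}, arXiv:2611.25068.

\bibitem[Ko]{Kol93} J.~Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. 113 (1993).

\bibitem[LS]{LS} H.~Lange and U.~Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. 156 (1977).

\bibitem[La1]{Lan04} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[La2]{Lan25} A.~Langer, \emph{Intersection theory and Chern classes on normal varieties}, preprint, 2022.

\bibitem[Loc]{Loc} \emph{Local fundamental group schemes of Frobenius-split varieties}, arXiv:2612.16072.

\bibitem[MS]{MS} V.~B.~Mehta and V.~Srinivas, \emph{Varieties in positive characteristic with trivial tangent bundle}, with an appendix by M.~V.~Nori and V.~Srinivas, Compositio Math. 64 (1987).

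\bibitem[OAI]{OAI} OpenAI, \emph{The abelianity conjecture for special compact K\"ahler manifolds}, preprint, 2026.

\bibitem[PZ]{PZ} Zs.~Patakfalvi and M.~Zdanowicz, \emph{On the Beauville--Bogomolov decomposition in characteristic $p\geq0$}, preprint, 2019.

\bibitem[Po]{Pol} T.~Polstra, \emph{A theorem about maximal Cohen--Macaulay modules}, Int. Math. Res. Not. (2022).

\bibitem[SS]{SS} K.~Schwede and K.~E.~Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. 224 (2010).

\bibitem[Wa]{Wah} J.~Wahl, \emph{Second Chern class and Riemann--Roch for vector bundles on resolutions of surface singularities}, Math. Ann. 295 (1993).

\end{thebibliography}

\end{document}
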